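# Spectral gaps of ensemble samplers for general log-concave distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Affine-invariant ensemble samplers move each of $N$ points using directions supplied by the others. They are widely used because they need no preconditioner, but whether a finite ensemble converges quickly has remained open. We show that it does for every log-concave target on $\mathbb R^d$, with no assumption on smoothness or conditioning. Our main tool is a Gibbs sampler with a latent Gaussian layer generated by the ensemble, adapted from ensemble Kalman methods for hierarchical models. Once $N$ exceeds a universal multiple of $d$, the ensemble Kalman sampler has the same spectral gap, up to universal factors, as Langevin dynamics preconditioned by the true covariance. This gap is at least $c/\log(d+1)$. We also show that the random-scan stretch move, the basic update of the `emcee` software, has relaxation time linear in $N$ and polynomial in $d$ for all $N\ge d+3$.

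*Keywords:* affine invariance; ensemble Kalman sampler; Gibbs sampler; Markov chain Monte Carlo; Poincaré inequality; stretch move

## 1 Introduction

### 1.1 Sampling with ensembles

Markov chain Monte Carlo methods slow down when the target is much wider in some directions than in others. For general log-concave targets, the standard remedy is to estimate a linear change of variables in a separate rounding phase (e.g., Lovász and Vempala, 2007). The Dikin walk avoids this phase, but it needs an explicit barrier for the support (Kannan and Narayanan, 2012).

In applications, a popular alternative is to let an ensemble of points set the scale of its own moves. Examples include adaptive direction sampling (Gilks et al., 1994) and the *stretch move* (Goodman and Weare, 2010), on which `emcee` is based (Foreman-Mackey et al., 2013). The theory includes qualitative convergence (Roberts and Gilks, 1994) and studies of high-dimensional behavior on particular targets (Huijser et al., 2022; Chen, 2025). These results do not bound the convergence rate from below.

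A second family comes from data assimilation. The *ensemble Kalman sampler* (EKS; Garbuno-Inigo et al., 2020a) preconditions Langevin dynamics by the ensemble covariance. With a finite-ensemble correction it is exact, and Garbuno-Inigo et al. (2020b) prove ergodicity without a rate. In the mean-field limit, rates free of conditioning are known for Gaussian targets (Garbuno-Inigo et al., 2020a; Carrillo and Vaes, 2021; Burger et al., 2025). For strongly log-concave targets, Garbuno-Inigo et al. (2020a) obtain a mean-field rate by assuming that the covariance stays bounded below. The comparisons of Ding and Li (2021) and Vaes (2024) between finite and infinite ensembles hold on bounded time intervals. Recent time-uniform results for ensemble Kalman *filters* concern linear Gaussian models (Del Moral et al., 2026; Cheng et al., 2026).

The common obstacle is collapse. An ensemble close to a hyperplane can hardly move across it, and it can come arbitrarily close to one. Affine invariance makes the rate the same for all affine images of a target, but does not show that this rate is positive. We know of no earlier lower bound on the spectral gap of a finite-ensemble EKS or stretch move that holds uniformly over log-concave targets.

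### 1.2 Log-concave targets

Throughout, $c$ and $C$ denote positive universal constants whose values may change. Let $\pi$ be an upper semicontinuous, log-concave probability density on $\mathbb R^d$ with covariance matrix $\Sigma$. Let $\kappa$ be the smallest number such that
$$
\operatorname{var}_\pi\varphi\le\kappa\int\nabla\varphi'\,\Sigma\,\nabla\varphi\,d\pi \tag{1}
$$
for all locally Lipschitz $\varphi$. Thus $1/\kappa$ is the spectral gap of Langevin dynamics preconditioned by the true covariance. Gaussian targets have $\kappa=1$, and in general $1\le\kappa\le C\log(d+1)$ (Klartag, 2023).

Each sampler below acts on an ensemble $(x_1,\dots,x_N)$ and is reversible for $\Pi=\pi^{\otimes N}$. If its Dirichlet form is $\mathcal E$, its *spectral gap* is $\gamma=\inf_f\mathcal E(f)/\operatorname{var}_\Pi f$.

#### 1.2.1 Examples

**Example 1 (Latent Gaussian model).** A discretized space-time field has a nondegenerate Gaussian prior and is observed through probit or log-linear Poisson data. For fixed hyperparameters, the posterior is log-concave. Its condition number can be arbitrarily large.

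**Example 2 (Convex body).** The target is uniform on a convex body that contains a known ball of radius $r$ and lies in a ball of radius $R$. The ratio $R/r$ may be exponentially large in $d$.

### 1.3 An ensemble Gibbs approach

We start from the ensemble Gibbs idea of Katzfuss, Stroud and Wikle (2017). They separate the non-Gaussian part of a state-space model from the rest by a latent Gaussian layer. Within a Gibbs sampler, they then make the Gaussian draw by shifting one ensemble member with the help of the others. Their ensemble stands in for a forecast distribution, so the resulting filter is approximate.

We instead let the other members supply the covariance of the latent layer itself, which makes the Gibbs sampler exact. Its Dirichlet form is a conditional variance, and so it can only decrease when we discard members or confine a member to a window. These two properties let us control collapse, and the bound for the EKS follows by comparison. For the stretch move, we use the same argument with a latent shift toward the other members. Table 1 lists the results.

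| Sampler | Ensemble size | Spectral gap for every log-concave target |
|---|---|---|
| EKS | $N\ge C(d+1)$ | between $c/\kappa$ and $C/\kappa$ |
| EKS | $N\ge d+3$ | at least $c\,d^{-5}$ |
| Gibbs ensemble sampler, step $h\le1$ | $N\ge C(d+1)$ | between $ch/(N\kappa)$ and $Ch/(N\kappa)$ |
| Stretch move | $N\ge d+3$ | at least $c/(Nd^{30})$ |

*Table 1: Main results (Propositions 5 and 6). In the last two rows, one step updates one member.*

Several ingredients come from elsewhere. With a fixed covariance, our Gibbs step is the proximal sampler (Lee et al., 2021; Chen et al., 2022). Leaving out the updated member to preserve exactness is standard (Goodman and Weare, 2010). The shifted resolvent in the proof of Proposition 2 is the barrier of Batson et al. (2012) and Srivastava and Vershynin (2013). Proposition 3 adapts the usual conductance argument to a sequence of line moves, in the spirit of Narayanan and Srivastava (2022).

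### 1.4 Overview and contributions

Section 2 recalls the two existing samplers. Section 3 develops the tools, chiefly an inequality describing escape from collapse. Section 4 introduces the Gibbs ensemble sampler and states the main results. Section 5 returns to the examples, and Section 6 lists what remains open. Proofs are collected in Appendix A.

## 2 Review of ensemble samplers

For an index set $A$, let $\bar x_A$ be the mean of the members $x_A$, and let
$$
T_A=\sum_{j\in A}(x_j-\bar x_A)(x_j-\bar x_A)'.
$$
Then $T_A\preceq T_B$ whenever $A\subset B$. We write $T$ for the full ensemble and $T_{-i}$ when member $i$ is left out. Expectations $E$ and variances of functions of the ensemble are taken under $\Pi$, and $E_B$ integrates out $x_B$ only. A superscript $(i)$ on a functional means that it acts on $x_i$ with the other members fixed. Almost surely, any $d+1$ members are affinely independent.

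### 2.1 Ensemble Kalman sampler

With $\widehat\Sigma=T/N$, the corrected, gradient-based EKS, also called ALDI, is
$$
dx_i=\widehat\Sigma\,\nabla\log\pi(x_i)\,dt+\frac{d+1}{N}(x_i-\bar x)\,dt+(2\widehat\Sigma)^{1/2}dW_i,\qquad i=1,\dots,N.
$$
Its Dirichlet form is
$$
\mathcal E_{\rm K}(f)=\sum_{i=1}^N E\big[\nabla_if'\,\widehat\Sigma\,\nabla_if\big].
$$
We define its gap $\gamma_{\rm K}$ using all locally Lipschitz $f\in L^2(\Pi)$. For nonsmooth $\pi$, the EKS means the reversible diffusion associated with the closure of this form.

### 2.2 Stretch move

We use the default stretch density $g(z)=(2z)^{-1/2}$ on $[1/2,2]$.

> **Algorithm 1: Stretch move.** Repeat:
> 1. Choose an ordered pair $i\ne j$ uniformly, and draw $z\sim g$.
> 2. Replace $x_i$ by $x^*=x_j+z(x_i-x_j)$ with probability $\min\{1,z^{d-1}\pi(x^*)/\pi(x_i)\}$.

For a possibly unnormalized density $\nu$ and an *anchor* $a\in\mathbb R^d$, put $x^z=a+z(x-a)$ and
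$$
\mathcal S_{\nu,a}(\varphi)=\frac12\iint\{\varphi(x)-\varphi(x^z)\}^2\min\{\nu(x),z^{d-1}\nu(x^z)\}\,g(z)\,dz\,dx .
$$
This quantity is nondecreasing in $\nu$. The Dirichlet form $\mathcal E_{\rm S}$ of Algorithm 1 is the average of $\mathcal S_{ij}(f)=E\,\mathcal S^{(i)}_{\pi,x_j}(f)$ over ordered pairs $i\ne j$. We denote its gap by $\gamma_{\rm S}$.

## 3 Preliminaries for the ensemble Gibbs approach

### 3.1 Basic inequalities

We use the following published results, in which $\nu$ is a log-concave probability density.

* **Tensorization** (Efron and Stein, 1981). For any partition of the indices into blocks $B$, $\operatorname{var}f\le\sum_BE(f-E_Bf)^2$.
* **Bounded support** (Kannan et al., 1995; Bobkov, 1999). If $\nu$ is supported in $\{x:(x-a)'Q^{-1}(x-a)\le1\}$, then $\operatorname{var}_\nu\varphi\le C\int\nabla\varphi'Q\nabla\varphi\,d\nu$.
* **Isoperimetry** (Dyer and Frieze, 1991; Lovász and Simonovits, 1993). Suppose that, in some norm, the support of $\nu$ has diameter at most $\Delta$ and two subsets $F_1,F_2$ are at distance at least $\delta$. Then $1-\nu(F_1\cup F_2)\ge(\delta/\Delta)\min\{\nu(F_1),\nu(F_2)\}$.
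* **Cheeger's inequality** (Lawler and Sokal, 1988). If a $\nu$-reversible chain satisfies $\mathcal E(1_F)\ge\Phi\min\{\nu(F),1-\nu(F)\}$ for all $F$, its gap is at least $c\Phi^2$.
* **Dilation** (Lovász and Simonovits, 1993; Guédon, 1999). If $q(x)$ is a norm of the vector $(1,x')'\in\mathbb R^{d+1}$, then $\nu(q>sr)\le\nu(q>r)^{(s+1)/2}$ for $r>0$ and $s\ge1$.

The dilation inequality has two consequences:
$$
\nu(q\le r)\le\tfrac23\quad\Longrightarrow\quad\nu(q\le tr)\le4t\,\nu(q\le r)\quad\text{for }0<t\le1, \tag{2}
$$
$$
\nu(q\le r)\ge\tfrac23\quad\Longrightarrow\quad\textstyle\int q^2d\nu\le5r^2. \tag{3}
$$
Indeed, it gives $\nu(q\le tr)\le-2t\log\nu(q>r)$, which implies (2). For (3), integrate the tail bound $\nu(q>sr)\le3^{-(s+1)/2}$.

We also need three elementary facts. First, for a finite measure $\nu$, let $\mathcal V_{\nu,W}(\varphi)=\min_m\int_W(\varphi-m)^2d\nu$. Splitting off the mean of $\varphi$ on $W$ shows that, for $w\subset W$,
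$$
\int_w\varphi^2d\nu\le2\mathcal V_{\nu,W}(\varphi)+2\frac{\nu(w)}{\nu(W)}\int\varphi^2d\nu, \tag{4}
$$
with $0/0=0$. Second, write $X=(1,x')'$ and $S_A=\sum_{j\in A}X_jX_j'$. Block inversion gives
$$
X'S_A^{-1}X=|A|^{-1}+(x-\bar x_A)'T_A^{-1}(x-\bar x_A). \tag{5}
$$
Third, any $d+2$ members include a *central member*, whose barycentric coordinates with respect to the other $d+1$ all lie in $[-1,1]$. To find one, take a nontrivial relation $\sum_j\alpha_jX_j=0$ and choose the largest $|\alpha_j|$.

### 3.2 The latent Gaussian layer

Let $x\sim\pi$ and $y\mid x\sim\mathcal N(x,Q)$ with $Q\succ0$. The Gibbs sampler that draws $y$ given $x$ and then $x$ given $y$ has Dirichlet form
$$
\mathcal D_Q(\varphi)=E\operatorname{var}\{\varphi(x)\mid y\}.
$$
The following properties are essentially known (cf. Chen et al., 2022).

**Proposition 1.**

*(a) If $Q\preceq\widetilde Q$, then $\mathcal D_Q\le\mathcal D_{\widetilde Q}$.*

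*(b) For locally Lipschitz $\varphi$, $\mathcal D_Q(\varphi)\le\int\nabla\varphi'Q\nabla\varphi\,d\pi$.*

*(c) If $\nu=\pi(\cdot\mid W)$ satisfies $\operatorname{var}_\nu\psi\le\lambda\int\nabla\psi'Q\nabla\psi\,d\nu$ for all Lipschitz $\psi$, then $\mathcal V_{\pi,W}(\varphi)\le(1+\lambda)\mathcal D_Q(\varphi)$ for all $\varphi\in L^2(\pi)$.*

### 3.3 Escape from collapse

In any large ensemble, most members lie in a small ellipsoid determined by the others, because leverages have a fixed sum. If the ensemble has collapsed, this ellipsoid misses most of the target. By (2), enlarging it by a constant factor then multiplies its probability. Hence most members can leave their small ellipsoids by moves on the scale of the ensemble itself.

**Proposition 2.** *Let $\pi$ have mean zero and covariance $I$. Let $\varepsilon=10^{-5}$, and let $A$ contain $n\ge(d+1)/\varepsilon$ indices. For each $i\in A$ there is a convex window*
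$$
W_i\subset\{x:(x-\bar x_{A\setminus i})'T_{A\setminus i}^{-1}(x-\bar x_{A\setminus i})\le1\},
$$
*depending only on $x_{A\setminus i}$, such that every $u\in L^2(\Pi)$ satisfies*
$$
Eu^2\le\frac8n\sum_{i\in A}E\,\mathcal V^{(i)}_{\pi,W_i}(u)+2E\big[u^2\,1\{T_A\succeq\varepsilon nI\}\big].
$$

### 3.4 Stretch moves with fixed anchors

Fix affinely independent anchors $a_0,\dots,a_d$. In this subsection, $q(x)$ is the $\ell^1$ norm of the barycentric coordinates of $x$, and $\mathcal S_\nu=\sum_{j=0}^d\mathcal S_{\nu,a_j}$. The next result plays the role of Proposition 1(c).

**Proposition 3.** *Let $\nu$ be a possibly unnormalized log-concave density supported on a compact convex set $\Omega$ that contains the anchors. Suppose that $q\le M$ on $\Omega$ and $\sup_\Omega\nu\le e^H\inf_\Omega\nu$. Then*
$$
\mathcal V_{\nu,\Omega}(\varphi)\le Cd^5(d+H)^4M^2\,\mathcal S_\nu(\varphi).
$$

A stretch toward an anchor of much lower density is usually rejected, so we must also keep track of density levels. Put
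$$
U=\log(\max\pi/\pi),\qquad\eta=\frac1{2(d+2)^2},\qquad L=4\log(2^{d+1}/\eta).
$$

**Proposition 4.** *Suppose that $v=\max_jU(a_j)<\infty$, and let $w=\{q\le d+1,\ |U-v|\le L\}$. Such anchor sets can be classified as good or bad so that the following hold for all $\varphi\in L^2(\pi)$.*

*(a) For any point $a$ with $U(a)<\infty$,*
$$
\int_{U\ge U(a)+L}\varphi^2d\pi\le32\,\mathcal S_{\pi,a}(\varphi)+\eta\int\varphi^2d\pi .
$$

*(b) For bad anchors, $\int_w\varphi^2d\pi\le Cd^{15}\mathcal S_\pi(\varphi)+\eta\int\varphi^2d\pi$.*

*(c) For good anchors, $\operatorname{var}_\pi\varphi\le Cd^{29}\mathcal S_\pi(\varphi)$.*

## 4 Ensemble samplers for log-concave targets

### 4.1 Gibbs ensemble sampler

> **Algorithm 2: Gibbs ensemble sampler.** Fix $0<h\le1$, and repeat:
> 1. Choose $i$ uniformly.
> 2. Form the latent vector $y=x_i+\sqrt{h/N}\sum_{j\ne i}\xi_j(x_j-\bar x_{-i})$, with independent standard normal $\xi_j$.
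> 3. Draw a new $x_i$ from the density proportional to $\pi(x)\,\mathcal N(y\mid x,hT_{-i}/N)$.

The transition operator is reversible for $\Pi$ and positive semidefinite. Its Dirichlet form is
$$
\frac1N\sum_{i=1}^ND_i(f),\qquad D_i(f)=E\,\mathcal D^{(i)}_{hT_{-i}/N}(f).
$$
We denote its gap by $\gamma_{\rm G}$.

### 4.2 Properties of the samplers

#### 4.2.1 Convergence

**Proposition 5.** *Let $\pi$ be any log-concave density on $\mathbb R^d$, and let $0<h\le1$.*

*(a) If $N\ge3\cdot10^5(d+1)$, then*
$$
\frac c\kappa\le\frac{N\gamma_{\rm G}}h\le\gamma_{\rm K}\le\frac C\kappa .
$$
*In particular, $\gamma_{\rm K}\ge c/\log(d+1)$.*

*(b) For every $N\ge d+3$, we have $\gamma_{\rm K}\ge N\gamma_{\rm G}/h\ge c\,d^{-5}$.*

By part (a), using the ensemble covariance in place of the true one changes the gap by at most a universal factor. The order of $N$ cannot be reduced, since an ensemble with $N\le d$ never leaves its affine hull.

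**Proposition 6.** *For every log-concave density on $\mathbb R^d$ and every $N\ge d+3$,*
$$
\gamma_{\rm S}\ge\frac c{N\,d^{30}} .
$$

The dependence on $N$ is optimal, because functions of a single member show that $\gamma_{\rm S}\le2/N$. The condition on $N$ is within one of the best possible. For $N\le d$ the affine hull is preserved, and for $N=d+1$ the orientation of the simplex is preserved, so the gap is zero in both cases.

#### 4.2.2 Computational cost

Suppose that the initial members are drawn independently from a density $\mu\le\beta\pi$. Then the initial $\chi^2$ distance from $\Pi$ is at most $\beta^N$. The law of the whole ensemble is therefore within $\delta$ of $\Pi$ in total variation at all times
$$
t\ge\gamma^{-1}\{N\log\beta+2\log(1/\delta)\}. \tag{6}
$$
For the stretch move, (6) refers to the lazy version, which stays put with probability $1/2$. For all three samplers, every square-integrable function has integrated autocorrelation time at most $2/\gamma$ at stationarity.

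One stretch step needs one evaluation of an unnormalized density and $O(d)$ other operations, so Proposition 6 bounds the running time. Proposition 5 counts continuous time or exact Gibbs updates. It does not account for discretizing the EKS or for carrying out Step 3 of Algorithm 2.

## 5 Examples revisited

In Example 1, an EKS of the size in Proposition 5(a) has autocorrelation times $O(\log(d+1))$. The constant does not depend on the prior covariance, the observation design, the number of observations or their values.

In Example 2, start the members uniformly in the known ball, so that $\beta\le(R/r)^d$. With $N=d+3$, the lazy stretch move reaches error $\delta$ after
$$
O\big(d^{33}\log(R/r)+d^{31}\log(1/\delta)\big)
$$
membership tests. Thus one time-homogeneous chain samples any convex body in time polynomial in $d$ and $\log(R/r)$, with no rounding phase and no barrier.

## 6 Conclusions

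Finite ensembles converge at rates free of conditioning on all log-concave targets. The latent Gaussian layer reduces the problem to variances on convex windows, and a leverage count shows that collapse forms no bottleneck.

The gap in Proposition 5(a) has the optimal order, but the constant in the ensemble size is far above values used in practice. The exponents 5 and 30 have not been optimized, and the second establishes only polynomial complexity. We have not treated $N=d+2$, time discretizations of the EKS, or the split-ensemble update order used in `emcee`. The burn-in bound (6) is probably not sharp.

## A Proofs

**Proof of Proposition 1.** For (a), an observation with noise covariance $\widetilde Q$ is obtained by adding independent noise to $y$. This cannot decrease the expected conditional variance.

For (b), the law of $x$ given $y$ is a Gaussian with covariance $Q$ times a log-concave function. The claim follows by averaging the inequality of Brascamp and Lieb (1976) over $y$.

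For (c), conditioning also on $1_W(x)$ shows that $\mathcal D_Q\ge\pi(W)\mathcal D^\nu_Q$, where $\mathcal D^\nu_Q$ is defined with $x\sim\nu$. It is therefore enough to prove $\operatorname{var}_\nu\varphi\le(1+\lambda)\mathcal D_Q^\nu(\varphi)$. Change coordinates so that $Q=I$. For bounded $\psi$, let $P\psi(x)=E\psi(x+\xi)$ with $\xi$ standard normal. Since $\nabla P\psi(x)=E[\xi\{\psi(x+\xi)-P\psi(x)\}]$, we have $|\nabla P\psi(x)|^2\le\operatorname{var}\{\psi(y)\mid x\}$. Hence
$$
\operatorname{var}_\nu P\psi\le\lambda\{\operatorname{var}\psi(y)-\operatorname{var}_\nu P\psi\}.
$$
On centered functions, $P$ thus has squared norm at most $\lambda/(1+\lambda)$. The same holds for its adjoint $\varphi\mapsto E\{\varphi(x)\mid y\}$. The law of total variance finishes the proof. ∎

**Proof of Proposition 2.** For $S\succ0$, let $\zeta(S)$ be the smallest $\zeta\in[0,\lambda_{\min}(S))$ with $\operatorname{tr}(S-\zeta I)^{-1}\ge1$. It exists because the trace increases continuously to infinity on this interval. Either $\zeta(S)=0$, or the trace at $\zeta(S)$ equals one. Put $\zeta_i=\zeta(S_{A\setminus i})$ and
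$$
q_i(x)^2=X'(S_{A\setminus i}-\zeta_iI)^{-1}X,\qquad W_i=\{q_i\le1/3\},\qquad w_i=\{q_i\le1/96\}.
$$
Since $\zeta_i\ge0$, identity (5) gives the stated inclusion for $W_i$. Since $\int XX'd\pi=I$, we have $\int q_i^2d\pi\ge1$. By (3), this forces $\pi(W_i)<2/3$, and (2) then gives $\pi(w_i)\le\pi(W_i)/8$. By (4),
$$
E[u^21\{x_i\in w_i\}]\le2E\,\mathcal V^{(i)}_{\pi,W_i}(u)+\tfrac14Eu^2. \tag{7}
$$

Let $G=\{T_A\succeq\varepsilon nI\}$. We claim that, outside $G$, at least $n/2$ indices satisfy $x_i\in w_i$. For $b\in\mathbb R^d$ and $\tilde b=(-b'\bar x_A,b')'$, we have $b'T_Ab=\tilde b'S_A\tilde b$ and $|\tilde b|\ge|b|$. Outside $G$, it follows that $\zeta:=\zeta(S_A)<\lambda_{\min}(S_A)<\varepsilon n$. The nonnegative numbers $\ell_i=X_i'(S_A-\zeta I)^{-1}X_i$ satisfy
$$
\sum_{i\in A}\ell_i=d+1+\zeta\operatorname{tr}(S_A-\zeta I)^{-1}=d+1+\zeta\le2\varepsilon n .
$$
So at least $n/2$ indices have $\ell_i\le4\varepsilon$. For such an index, $S_{A\setminus i}-\zeta I\succ0$ because $\ell_i<1$. Moreover,
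$$
\operatorname{tr}(S_{A\setminus i}-\zeta I)^{-1}\ge\operatorname{tr}(S_A-\zeta I)^{-1}\ge1,
$$
so $\zeta_i\le\zeta$. By the Sherman–Morrison formula,
$$
q_i(x_i)^2\le X_i'(S_{A\setminus i}-\zeta I)^{-1}X_i=\frac{\ell_i}{1-\ell_i}\le8\varepsilon<96^{-2}.
$$
This proves the claim. Summing (7) over $i\in A$ and dividing by $n/2$ yields
$$
E[u^21_{G^c}]\le\frac4n\sum_{i\in A}E\,\mathcal V^{(i)}_{\pi,W_i}(u)+\frac12Eu^2 .
$$
Add $E[u^21_G]$ to both sides and rearrange. ∎

**Proof of Proposition 3.** Both sides are homogeneous in $\nu$, so let $\nu$ be a probability density. Put $\tau=1/\{2(d+H)\}$ and $s=\tau/(d+1)$. For $x,a\in\Omega$ and $\lambda\in[1-\tau,1]$, log-concavity gives
$$
\lambda^d\,\nu(\lambda x+(1-\lambda)a)\ge(1-\tau)^de^{-\tau H}\nu(x)\ge\nu(x)/2. \tag{8}
$$
Let $x\sim\nu$, and let $b$ be independent and uniform on $[0,s]^{d+1}$. Define the latent shift
$$
y(x,b)=x+\sum_{k=0}^db_k(a_k-x).
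$$

*Step 1: the shift is a sequence of stretches.* For $j=0,\dots,d+1$, let
$$
m_j=1-\sum_{k\ge j}b_k,\qquad y_j=\frac{m_0x+\sum_{k<j}b_ka_k}{m_j}\in\Omega .
$$
Then $y_0=x$ and $y_{d+1}=y(x,b)$. Also $y_{j+1}=a_j+z_j(y_j-a_j)$, where
$$
z_j=m_j/m_{j+1}=1-b_j/m_{j+1}\in[1-\tau,1].
$$
Since $m_{j+1}$ does not involve $b_j$, the density of $z_j$ is at most $1/s$. Given $b$, the point $y_j$ is the image of $x$ under a homothety with center in $\Omega$ and ratio $m_0/m_j\ge1-\tau$. By (8), its conditional density is at most $2\nu$. The joint density of $(y_j,z_j)$ is thus at most $2\nu/s$.

For $z\in[1-\tau,1]$, we have $g(z)\ge1/2$, and (8) shows that the acceptance probability is at least $1/2$. A union bound over $j$ now gives, for every measurable $F\subset\Omega$,
$$
p_F:=P\{1_F(x)\ne1_F(y(x,b))\}\le\frac{16}s\,\mathcal S_\nu(1_F). \tag{9}
$$

*Step 2: nearby points have overlapping shifts.* Write $\tilde x-x=\sum_k\delta_ka_k$ with $\sum_k\delta_k=0$, and define the norm $\|\tilde x-x\|=\sum_k|\delta_k|$. Then
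$$
y(\tilde x,b)=y\Big(x,\ b+\big(1-\textstyle\sum_kb_k\big)\delta\Big).
$$
The affine map applied to $b$ has determinant $1-\sum_k\delta_k=1$. On the cube, it moves coordinate $k$ by at most $|\delta_k|$, in a fixed direction. So the laws of $y(x,b)$ and $y(\tilde x,b)$ are within $\|\tilde x-x\|/s$ in total variation.

*Step 3: conductance.* Let $F_1\subset F$ and $F_2\subset\Omega\setminus F$ consist of the points from which the shift crosses to the other set with probability less than $1/4$. By Step 2, these sets are at distance at least $s/2$. Also $p_F\ge\{1-\nu(F_1\cup F_2)\}/4$.

Let $\alpha=\min\{\nu(F),1-\nu(F)\}$. If either $F_1$ or $F_2$ has measure less than $\alpha/2$, then $p_F\ge\alpha/8$. Otherwise, isoperimetry with diameter $2M$ gives $p_F\ge s\alpha/(32M)$. By (9), the chain with Dirichlet form $\mathcal S_\nu/(d+1)$ has conductance at least $cs^2/(dM)$. Cheeger's inequality gives $\operatorname{var}_\nu\varphi\le CdM^2s^{-4}\mathcal S_\nu(\varphi)$, which is the claim. ∎

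**Proof of Proposition 4.** For (a), let $U(a)+L\le U(x)<\infty$ and $z\in[1/2,3/4]$. Convexity gives $U(x^z)\le U(x)-L/4$, that is, $\pi(x)\le\eta2^{-d-1}\pi(x^z)$. In particular, the move is accepted with probability one. Integrate
$$
\varphi(x)^2\le2\{\varphi(x)-\varphi(x^z)\}^2+2\varphi(x^z)^2
$$
against $\pi$ over these $x$, and average over $z\in[1/2,3/4]$. The first term contributes at most $32\,\mathcal S_{\pi,a}(\varphi)$, since $g\ge1/2$. The second contributes at most $\eta\int\varphi^2d\pi$, since the change of variables to $x^z$ costs a factor $z^{-d}\le2^d$.

For (b) and (c), put $M=8(d+1)/\eta$ and $v_0=6dL/\eta$. Note that $L\le Cd$, $M\le Cd^3$ and $v_0\le Cd^4$. Define
$$
K=\{U\le v+L\},\qquad W=K\cap\{q\le M\},\qquad\nu=\min\{\pi,\ e^{L-v}\max\pi\}\,1_K .
$$
The sets $K$ and $W$ are compact and convex, and they contain $w$ and the anchors. The density $\nu$ is log-concave and varies on $K$ by a factor of at most $e^{2L}$. It satisfies $\nu\le\pi$, with equality on $w$. Call the anchors *good* if $\nu(W)>\frac23\nu(K)$ and $v\le v_0$, and *bad* otherwise.

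*Bad anchors.* We first show that $\nu(w)\le\eta\,\nu(W)/2$. If $\nu(W)\le\frac23\nu(K)$, this follows from (2) with $t=(d+1)/M$.

Otherwise $v>v_0$. The set $K_-=\{U<v-L\}$ contains the image of $K$ under every homothety centered at a mode with positive ratio less than $(v-L)/(v+L)$. Since $\nu$ is constant and maximal on $K_-$,
$$
\frac{\nu(w)}{\nu(K)}\le\frac{\operatorname{vol}(K\setminus K_-)}{\operatorname{vol}K}\le\frac{2dL}{v+L}\le\frac\eta3 .
$$
As $\nu(W)>\frac23\nu(K)$, the same bound follows.

Now apply (4) to $\nu$, and apply Proposition 3 to $\nu1_W$ with $H=2L$. Since $\mathcal S_{\nu1_W}\le\mathcal S_\pi$, this proves (b).

*Good anchors.* Fix $x\in K$ and let $\tau=1/\{2(d+2L)\}$. By (8), the image of $W$ under $p\mapsto(1-\tau)p+\tau x$ has $\nu$-measure greater than $\nu(K)/3$, and so it meets $W$. The triangle inequality in $\mathbb R^{d+1}$ then gives $\tau q(x)\le2M$. Thus $q\le Cd^4$ on $K$.

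Apply Proposition 3 to $\pi1_K$ with $H=v_0+L\le Cd^4$. For some constant $m$,
$$
\int_K(\varphi-m)^2d\pi\le Cd^{29}\mathcal S_\pi(\varphi).
$$
Part (a), with $a=a_0$, bounds the integral over $K^c$ by $32\,\mathcal S_\pi(\varphi)+\eta\int(\varphi-m)^2d\pi$. Adding the two bounds and rearranging proves (c). ∎

**Proof of Proposition 5.** The gaps and $\kappa$ are affine invariant, so let $\pi$ have mean zero and covariance $I$. Proposition 1(b) and $T_{-i}\preceq T$ give $\sum_iD_i\le h\,\mathcal E_{\rm K}$. Hence $N\gamma_{\rm G}/h\le\gamma_{\rm K}$.

For $i\in A$, let $D_i^A(f)=E\,\mathcal D^{(i)}_{hT_{A\setminus i}/N}(f)$. If $B$ is disjoint from $A$, the corresponding update neither changes nor uses $x_B$. So $f-E_Bf$ and $E_Bf$ are orthogonal for this form. Together with Proposition 1(a), this gives
$$
D_i^A(f-E_Bf)\le D_i^A(f)\le D_i(f). \tag{10}
$$

*Lower bound in (a).* Partition the indices into sets $A$ and $B$, each of size at least $N/3$. Apply Proposition 2 to $A$ and $u=f-E_Bf$. The bounded-support inequality, Proposition 1(c) and (10) give
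$$
E\,\mathcal V^{(i)}_{\pi,W_i}(u)\le(1+CN/h)\,D_i^A(u)\le(CN/h)\,D_i(f).
$$
The event $G=\{T_A\succeq\varepsilon|A|I\}$ depends only on $x_A$. On $G$, every $j\in B$ has $hT_{-j}/N\succeq(h\varepsilon/3)I$. Tensorization within $B$, (1) and Proposition 1(c) with $W=\mathbb R^d$ give
$$
E[u^21_G]\le\sum_{j\in B}E[(f-E_jf)^21_G]\le\Big(1+\frac{3\kappa}{h\varepsilon}\Big)\sum_{j\in B}D_j(f).
$$
The factor $8/|A|$ in Proposition 2 cancels the factor $N$ in the first bound. Therefore
$$
E(f-E_Bf)^2\le\frac{C\kappa}h\sum_{i=1}^ND_i(f).
$$
The same holds with $A$ and $B$ exchanged. Tensorization over the two blocks gives $N\gamma_{\rm G}/h\ge c/\kappa$.

*Upper bound in (a).* For a log-concave law, the Poincaré constant is at most a universal multiple of the supremum of the variances of 1-Lipschitz functions (Milman, 2009). So some 1-Lipschitz $\varphi$ has $\operatorname{var}_\pi\varphi\ge c\kappa$. From
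$$
T=T_{-1}+\tfrac{N-1}N(x_1-\bar x_{-1})(x_1-\bar x_{-1})',
$$
we get $E(T\mid x_1)\preceq NI+x_1x_1'$. The function $f=\varphi(x_1)$ therefore has $\mathcal E_{\rm K}(f)\le1+d/N\le2$.

*Part (b).* By (a), we may assume $N\le Cd$. Fix an index $k$ and a set $A$ of $d+2$ other indices, and let $u=f-E_kf$. For $i\in A$, let $q_i(x)^2=X'S_{A\setminus i}^{-1}X$. This is the sum of the squared barycentric coordinates of $x$ with respect to $x_{A\setminus i}$. Put $M=16(d+2)\sqrt{d+1}$ and
$$
w_i=\{q_i\le\sqrt{d+1}\},\qquad W_i=\{q_i\le M\}.
$$
Let $G$ be the event that $\pi(W_i)>2/3$ for some $i\in A$. A central member satisfies $x_i\in w_i$, so
$$
1\le1_G+\sum_{i\in A}1\{x_i\in w_i,\ \pi(W_i)\le2/3\}.
$$
When $\pi(W_i)\le2/3$, inequality (2) gives $\pi(w_i)\le\pi(W_i)/\{4(d+2)\}$. Multiply the last display by $u^2$, take expectations, use (4) and rearrange:
$$
Eu^2\le4\sum_{i\in A}E\,\mathcal V^{(i)}_{\pi,W_i}(u)+2E[u^21_G].
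$$
By (5), the bounded-support inequality, Proposition 1(c) and (10), the $i$th summand is at most $(CNM^2/h)D_i(f)$.

On $G$, (3) and (5) give $\operatorname{tr}T_{A\setminus i}^{-1}\le5M^2$ for some $i$, and hence $5M^2T_{-k}\succeq I$. By (1) and Proposition 1(c), $E[u^21_G]\le(C\kappa NM^2/h)D_k(f)$.

Average over $A$, sum over $k$ and use tensorization. This gives
$$
\operatorname{var}f\le\frac{CNM^2(d+\kappa)}h\sum_iD_i(f)\le\frac{Cd^5}h\sum_iD_i(f).\qquad∎
$$

**Proof of Proposition 6.** Again fix $k$ and a set $A$ of $d+2$ other indices, and let $u=f-E_kf$. For $i\in A$, let $w_i$ be the set $w$ of Proposition 4 for the anchors $x_{A\setminus i}$. Let $G$ be the event that $x_{A\setminus i}$ is good for some $i\in A$.

If the values $U(x_j)$, $j\in A$, all differ by less than $L$, then a central member satisfies $x_i\in w_i$. Hence, almost surely,
$$
1\le1_G+\sum_{i\ne j\in A}1\{U(x_i)\ge U(x_j)+L\}+\sum_{i\in A}1\{x_i\in w_i,\ x_{A\setminus i}\text{ is bad}\}.
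$$
The two sums contain $(d+2)^2=1/(2\eta)$ terms in total. Multiply by $u^2$, take expectations, and apply Proposition 4(a) or 4(b) to each term in the variable $x_i$. We obtain
$$
Eu^2\le E[u^21_G]+Cd^{15}\sum_{i\ne j\in A}\mathcal S_{ij}(u)+\tfrac12Eu^2 .
$$
Moves within $A$ neither change nor use $x_k$, so $\mathcal S_{ij}(u)\le\mathcal S_{ij}(f)$, as in (10). The event $G$ does not depend on $x_k$, and on $G$ we can apply Proposition 4(c) in the variable $x_k$. Thus
$$
E(f-E_kf)^2\le Cd^{29}\sum_{j\in A}\mathcal S_{kj}(f)+Cd^{15}\sum_{i\ne j\in A}\mathcal S_{ij}(f).
$$
Averaging over all choices of $(k,A)$ gives $N^{-1}\sum_kE(f-E_kf)^2\le Cd^{30}\mathcal E_{\rm S}(f)$. By tensorization, $\operatorname{var}f\le CNd^{30}\mathcal E_{\rm S}(f)$. ∎
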